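\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\D{\mathbb D}
\def\eps{\varepsilon}
\def\cH{\mathcal H}
\def\rH{\mathrm H}
\def\id{\mathrm{id}}
\def\Ham{\mathrm{Ham}}
\def\OHam{\overline{\mathrm{Ham}}}
\def\Hameo{\mathrm{Hameo}}
\def\FHomeo{\mathrm{FHomeo}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Imm}{Im}

\begin{document}

\title{The critical H\"older exponent for strong\\ Hamiltonian homeomorphisms of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

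\begin{abstract}
Buhovsky showed that the Oh--M\"uller group of strong Hamiltonian homeomorphisms of the sphere is smaller than the group of finite energy homeomorphisms. We find the exact H\"older regularity at which the two groups separate, on every closed surface. His theorem, and his infinite-dimensional flats in the quotient, can be realized by homeomorphisms which are $1/3$-H\"older together with their inverses. On the other hand, every Hamiltonian homeomorphism with a H\"older exponent greater than $1/3$ lies in the Oh--M\"uller group.
\end{abstract}

\section{Introduction}

Throughout, $(M,\omega)$ is a closed connected symplectic surface of area $1$. Between the group $\Ham(M)$ of Hamiltonian diffeomorphisms and its $C^0$ closure $\OHam(M)$ lie two normal subgroups of the closure,
$$ \Hameo(M)\subset\FHomeo(M). $$
The first was introduced by Oh and M\"uller \cite{OM}, and the second by Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CHS-1}. Fathi's simplicity question was settled by proving that $\FHomeo(M)\neq\OHam(M)$ \cite{CHS-1,CHS-2,PS,CHMSS-1}. Buhovsky \cite{Bu} then proved that $\Hameo(S^2)\neq\FHomeo(S^2)$, found an isometric copy of $l^\infty/c_0$ in the quotient, and remarked that the first result extends to all closed surfaces. Later work produced further normal subgroups and extensions of the Calabi homomorphism \cite{CHMSS-2,MT,ES}.

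The examples in \cite{Bu} come with no modulus of continuity, and one may ask how regular an element outside $\Hameo(M)$ can be. The closest earlier results that we know concern the Calabi invariant. It was extended to Lipschitz homeomorphisms by Fathi \cite{F}, to quasiconformal ones by Ha\"issinsky \cite{Ha}, and to some further groups by Humili\`ere \cite{Hu}. A similar regularity problem for packing stability is studied by Edtmair \cite{Ed}. We are not aware of an earlier result placing a H\"older class inside $\Hameo(M)$. In this article we determine which H\"older classes lie there.

We use the conventions of \cite{Bu}; further notation is collected in Section \ref{sec:notation}. For a function $H$ on $M\times[0,1]$ put $\|H\|=\max|H|$ and $\|H\|_{(1,\infty)}=\int_0^1\max|H_t|\,dt$. Call $H$ normalized if every $H_t$ has mean zero. The Hofer norm $\|\phi\|_\rH$ is the infimum of $\|H\|_{(1,\infty)}$ over normalized $H$ with $\phi_H^1=\phi$, and $d_\rH$ is the associated metric.

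\begin{definition}
For $\varphi\in\OHam(M)$, let $\|\varphi\|_\cH$ be the infimum of $\liminf\|\phi_k\|_\rH$ over all sequences $\phi_k\in\Ham(M)$ converging uniformly to $\varphi$. The group $\FHomeo(M)$ consists of those $\varphi$ with $\|\varphi\|_\cH<\infty$. The group $\Hameo(M)$ consists of the endpoints of paths of homeomorphisms that are uniform limits of smooth flows $(\phi^t_{H_k})$, where $H_k$ converges in $\|\cdot\|_{(1,\infty)}$ to a continuous function.
\end{definition}

Embed $M$ in some $\R^N$, and let $\|\cdot\|_\alpha$ be the sum of the uniform norm and the $\alpha$-H\"older seminorm of a map to $\R^N$. Put
$$ d_\alpha(\varphi,\psi)=\|\varphi-\psi\|_\alpha+\|\varphi^{-1}-\psi^{-1}\|_\alpha , $$
and call $\varphi$ \emph{bi-$\alpha$-H\"older} if $d_\alpha(\varphi,\id)<\infty$.

\begin{theorem}\label{thm:main}
For each $E>0$ there is a continuous path $(\varphi^t)_{t\in[0,1]}$ of homeomorphisms of $M$ with the following properties.
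\begin{enumerate}
\item[(1)] It is a uniform limit of flows of normalized smooth Hamiltonians of $L^{(1,\infty)}$ norm at most $E$.
\item[(2)] If $\psi_k\in\Ham(M)$ converge uniformly to $\varphi^1$, then $\liminf d_\rH(\psi_k,\psi)\geqslant E$ for all $\psi\in\Ham(M)$.
\item[(3)] The maps $\varphi^t$ are bi-$\frac13$-H\"older, uniformly in $t$.
\end{enumerate}
The path can be taken arbitrarily $d_{1/3}$-close, uniformly in $t$, to any given smooth Hamiltonian flow of Hofer length at most $E$.
\end{theorem}

Without (3), and with $C^0$ closeness in the last sentence, this is \cite[Theorem 1.4]{Bu}. As explained there, (1) and (2) imply that $\varphi^1\in\FHomeo(M)\setminus\Hameo(M)$. Our second theorem shows that the exponent in (3) is the best possible, even if nothing is asked of the inverse.

\begin{theorem}\label{thm:regular}
Every $\varphi\in\OHam(M)$ that is $\alpha$-H\"older for some $\alpha>1/3$ belongs to $\Hameo(M)$. More generally, this holds if $\varphi$ has a continuous increasing modulus of continuity $\varpi$ with
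$$ \int_0^1\frac{\varpi(\delta)^3}{\delta^2}\,d\delta<\infty . $$
\end{theorem}

\begin{corollary}\label{cor:main}
For $0<\alpha\leqslant1$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\alpha>1/3$.
\item[(b)] Every bi-$\alpha$-H\"older element of $\FHomeo(M)$ lies in $\Hameo(M)$.
\item[(c)] Every bi-$\alpha$-H\"older element of $\OHam(M)$ lies in $\FHomeo(M)$.
\item[(d)] If $\phi_k\in\Ham(M)$ and $d_\alpha(\phi_k,\id)\to0$, then $\|\phi_k\|_\rH\to0$.
\end{enumerate}
\end{corollary}

The exponent has a simple source. A Hamiltonian of height $1$ on a disc of radius $\rho$ twists the disc about $\rho^{-2}$ times, so it moves points at distance $\rho^3$ to distance $\rho$. To reach the exponent $1/3$ itself we nest infinitely many such twists, each placed where the earlier ones act by isometries. For Theorem \ref{thm:regular} we show that no map can twist more efficiently. The key point is that a simple lattice path with $m$ edges makes only $O(\sqrt m)$ turns around any of its points.

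The proof of Theorem \ref{thm:regular} uses no Floer theory. Our lower bounds use the following known result. There are functionals $c_m:C^\infty(M\times[0,1])\to\R$ and finite unions of circles $L_m\subset M$, $m\geqslant1$, with these properties:
\begin{enumerate}
\item {\em (Hofer-Lipschitz)} $|c_m(G)-c_m(H)|\leqslant\|G-H\|_{(1,\infty)}$.
\item {\em (Support)} If $G$ vanishes near $L_m\times[0,1]$, then $c_m(G)=0$ and $c_m(H\sharp G)=c_m(H)$.
\item {\em (Calabi)} $c_m(H)\to\int_0^1\int_MH_t\,\omega\,dt$ as $m\to\infty$.
\item {\em ($C^0$-continuity)} Each difference $c_m-c_{m'}$ depends only on the time-$1$ map, is $2$-Lipschitz for $d_\rH$, and extends $C^0$-continuously to $\OHam(M)$.
\end{enumerate}
On the sphere take the estimators $c^0_{m,B_m}$ of \cite{PS} with $B_m\to0$, whose Calabi property is \cite[Theorem 1.7]{Bu}. In positive genus take the invariants of an equidistributed sequence of links \cite[Theorems 1.1 and 1.13, Section 3]{CHMSS-1}. In both cases the Support property follows from Lagrangian control and subadditivity, applied to $G$ and to the Hamiltonian of the inverse flow.

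\subsection{The quotient $\FHomeo(M)/\Hameo(M)$}

Give this quotient the pseudo-norm induced by $\|\cdot\|_\cH$, and give $l^\infty/c_0$ the norm $\limsup|s_k|$. The flats of \cite[Theorem 1.8]{Bu} also exist at the critical exponent, and on every surface.

\begin{theorem}\label{thm:flats}
There is an isometric group embedding $l^\infty/c_0\to\FHomeo(M)/\Hameo(M)$ such that every class in its image contains a bi-$\frac13$-H\"older homeomorphism.
\end{theorem}

By Theorem \ref{thm:regular}, no non-trivial class contains a homeomorphism with a larger exponent.

\subsection{Notation and preliminary remarks}\label{sec:notation}

We fix a Riemannian distance $d$ on $M$ and a finite atlas of Darboux charts. We write $A\lesssim B$ if $A\leqslant CB$ with $C$ depending only on such fixed data. The \emph{displacement} of a map $g$ is $\max d(g(x),x)$. The Hamiltonian $(H\sharp G)_t=H_t+G_t\circ(\phi_H^t)^{-1}$ generates $\phi_H^t\phi_G^t$. All embeddings of surfaces preserve orientation.

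\medskip\noindent{\em Turning and twist.} The \emph{turning} of a smooth regular plane curve is the oscillation of a continuous branch of its tangent angle, over one circuit if the curve is closed. For a smooth embedding $f$ of a simply connected plane domain, let $\rot f$ be a continuous branch of the angle of $Df\cdot e_1$. The \emph{twist} $\tw(f,X)$ is the oscillation of $\rot f$ on a set $X$. The action of a linear map on lifted angles is monotone and commutes with translation by $\pi$. So for any non-vanishing vector field $V$, and suitable branches,
\begin{equation}\label{eq:rot}
|\arg(Df\cdot V)-\arg V-\rot f|<\pi .
\end{equation}
Hence the following hold up to an additive error of $2\pi$. Twist is subadditive under composition and unchanged by inversion. For a curve $\gamma$, each of the three numbers $\tw(f,\gamma)$, the turning of $\gamma$, and the turning of $f(\gamma)$ is at most the sum of the other two.

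On $M$ we measure these quantities in charts. Call a set \emph{small} if its diameter is below a fixed threshold, chosen so that small sets lie well inside charts and transition maps have bounded twist on them. We say that $f$ has \emph{twist at most $K$ at scale $r$} if, for every ball $B$ of radius $r$, the set $f(B)$ is small and $\tw(f,B)\leqslant K$. Multiplying the scale by a fixed constant multiplies $K+1$ by at most a constant, as long as the images stay small.

\medskip\noindent{\em Extensions and flux.} We use some standard consequences of the theorems of Schoenflies, Smale and Moser. An area-preserving germ given near the ends of an arc extends along the arc, taking it to any prescribed arc that has the right germs at its ends. An area-preserving germ along the boundary of a disc extends over the disc if the image curve bounds the same area. A compactly supported area-preserving diffeomorphism of an open disc is Hamiltonian.

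Fix simple loops $\gamma_i$ generating $H_1(M)$. If an area-preserving diffeomorphism $g$ has sufficiently small displacement $r$, then the signed area between $\gamma_i$ and $g(\gamma_i)$ is $O(r)$. The map $g$ is Hamiltonian exactly when all these areas vanish.

\medskip\noindent{\em Triangulations.} Regular subdivision of a fixed smooth triangulation gives, for each small $R$, a triangulation $\mathcal T_R$ with the following properties. Triangles have diameter $\lesssim R$, and edges have bounded turning. Write $B_v(\rho)$ for the round disc of radius $\rho$ about a vertex $v$, in a chart. The discs $B_v(5R)$ are disjoint. Each meets only the edges at $v$, and these cross the concentric circles once and transversally. Outside the discs $B_v(R/2)$, distinct edges are at distance $\gtrsim R$. We take the loops $\gamma_i$ in the $1$-skeleton of the fixed triangulation.

\section{Proofs}

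The examples rest on two lemmas.

\begin{lemma}\label{lem:flow}
Let $U\subset\R^2$ be an open disc and let $T,\eta>0$. There is a smooth family of functions $K_s:U\to[0,1]$, $s\in\R$, with support in a fixed compact set, such that:
\begin{enumerate}
\item[(1)] the integral $\kappa=\int_UK_s$ is independent of $s$, and $\kappa\geqslant(1-\eta)|U|$;
\item[(2)] the flow $Y^s$ of this Hamiltonian satisfies $\|(Y^s)^{\pm1}-\id\|_{1/3}\leqslant\eta$ for $|s|\leqslant T$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:mean}
Let $H$ be a smooth Hamiltonian on $M$, let $c\in\R$ and $\eta>0$, and let $\Lambda$ be a finite union of circles. There is a Hamiltonian $G$ vanishing near $\Lambda$ such that $H'=H\sharp G$ satisfies, for all $t$,
$$ \|H'\|\leqslant\max(\|H\|,|c|)+\eta,\qquad \Big|\int_MH'_t\,\omega-c\Big|\leqslant\eta,\qquad d_{1/3}(\phi_{H'}^t,\phi_H^t)\leqslant\eta . $$
\end{lemma}

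The idea of using the room between $H$ and its bound on small discs comes from \cite[Lemma 2.3]{Bu}. Taking $c=0$ and subtracting the mean of $H'$, we see that
\begin{equation}\label{eq:unnormalized}
\|\phi_H^1\|_\cH\leqslant\|H\|\quad\text{for every $H$, normalized or not.}
\end{equation}

Theorem \ref{thm:regular} rests on two propositions.

\begin{proposition}\label{prop:approx}
There is a constant $C_0$ with the following property. Let $\varphi\in\OHam(M)$ and $0<\eps\leqslant r$. Suppose that $d(x,y)\leqslant\eps$ implies $d(\varphi(x),\varphi(y))\leqslant r$, and that balls of radius $C_0r$ and their preimages under $\varphi$ are small. Then there is $f\in\Ham(M)$ such that $\varphi f$ has displacement $\lesssim r$ and $f$ has twist $\lesssim r/\eps$ at scale $r$.
\end{proposition}

\begin{proposition}\label{prop:hofer}
Let $r$ be sufficiently small and $K\geqslant1$. Suppose that $\theta\in\Ham(M)$ has displacement at most $r$ and twist at most $K$ at scale $r$. Then $\theta=\phi_G^1$, where $\|G\|\lesssim r+Kr^2$ and every $\phi_G^t$ has displacement $\lesssim r$.
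\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $H_0$ be the normalized Hamiltonian of the given flow. After multiplying it by a constant slightly below $1$ and reparametrizing time, we may assume $\|H_0\|<E$. Fix $\eps>0$ and numbers $\|H_0\|<E_0<E_1<\cdots$ converging to $E$.

We choose Hamiltonians $H_k$ and indices $m_1<m_2<\cdots$ inductively. Obtain $H_k$ from $H_{k-1}$ by Lemma \ref{lem:mean}, with
$$ c=(-1)^kE_{k-1},\qquad \Lambda=L_{m_1}\cup\dots\cup L_{m_{k-1}},\qquad \eta=\min(2^{-k}\eps,\,E_k-E_{k-1}). $$
Then $\|H_k\|\leqslant E_k$. By the Calabi property, choose $m_k$ so that $c_{m_k}(H_k)$ is within $1/k$ of the integral of $H_k$.

The flows $\phi_{H_k}^t$ converge in $d_{1/3}$, uniformly in $t$. Their limit $\varphi^t$ satisfies (3) and is $\eps$-close to $\phi^t_{H_0}$. To get (1), apply Lemma \ref{lem:mean} to $H_k$ with $c=0$ and $\eta=(E-E_k)/2$, and subtract the mean.

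For (2), put $\tau_k=c_{m_k}-c_{m_{k+1}}$. By the Support property, $c_{m_k}(H_n)=c_{m_k}(H_k)$ for $n\geqslant k$. By $C^0$-continuity,
$$ \tau_k(\varphi^1)=c_{m_k}(H_k)-c_{m_{k+1}}(H_{k+1}),\qquad\text{so}\qquad|\tau_k(\varphi^1)|\to2E . $$
If $\psi_j\to\varphi^1$ uniformly and $\psi\in\Ham(M)$, then for every $k$
$$ 2\liminf_jd_\rH(\psi_j,\psi)\geqslant|\tau_k(\varphi^1)-\tau_k(\psi)| . $$
The Calabi property gives $\tau_k(\psi)\to0$, and (2) follows. \qed

\subsection{Proof of Theorem \ref{thm:regular} and Corollary \ref{cor:main}}

Replacing $\varpi(\delta)$ by $\varpi(\delta)+\delta$, we may assume that $\varpi(\delta)\geqslant\delta$ and that $\varpi$ is strictly increasing. Take $r_0$ small, and put $r_k=2^{-k}r_0$ and $\eps_k=\varpi^{-1}(r_k)$. Since $\varpi(\delta)^3\geqslant\sum_{k:\,\eps_k\leqslant\delta}(r_k^3-r_{k+1}^3)$, the hypothesis gives
\begin{equation}\label{eq:sum}
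\sum_kr_k^3/\eps_k<\infty .
\end{equation}

Let $f_k$ be given by Proposition \ref{prop:approx} for $(\eps_k,r_k)$, and put $\theta_k=f_k^{-1}f_{k+1}=(\varphi f_k)^{-1}(\varphi f_{k+1})$. Its displacement is $\lesssim r_k$. So if $B$ is a ball of radius $\lesssim r_k$, then $f_{k+1}(B)\subset f_k(B')$ for another such ball $B'$. It follows that $\theta_k$ has twist $\lesssim r_{k+1}/\eps_{k+1}$ at scale $r_k$. By Proposition \ref{prop:hofer}, $\theta_k=\phi^1_{G_k}$, where $\phi^t_{G_k}$ has displacement $\lesssim r_k$ and
\begin{equation}\label{eq:step}
\|G_k\|\lesssim r_k+r_{k+1}^3/\eps_{k+1}.
\end{equation}

By \eqref{eq:sum}, $\sum\|G_k\|<\infty$. Hence there are $\ell_k>0$ with $\sum\ell_k=1/2$ and $\|G_k\|/\ell_k\to0$. During $[0,\frac12]$ run a Hamiltonian isotopy from $\id$ to $f_0$. Then run the paths $f_k\phi^t_{G_k}$ in turn, on intervals of length $\ell_k$, each reparametrized to be stationary near its ends. The resulting Hamiltonian tends uniformly to $0$ as $t\to1$. It is therefore continuous, and is the uniform limit of its smooth truncations.

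The maps $\varphi f_k\phi^t_{G_k}$ have displacement $\lesssim r_k$. So the path extends continuously to $t=1$ with value $\varphi^{-1}$, and the truncated flows converge to it uniformly. Thus $\varphi^{-1}$, and hence $\varphi$, lies in $\Hameo(M)$. This proves Theorem \ref{thm:regular}, and also that (a) implies (b) and (c).

To see that (a) implies (d), let $\varphi$ be smooth with $d_\alpha(\varphi,\id)\leqslant r_0$, where $r_0$ is small. Use $\varpi(\delta)=C\delta^\alpha$ with a fixed $C$, and take $f_0=\id$. By \eqref{eq:step}, $\|f_k\|_\rH\lesssim r_0+r_0^{3-1/\alpha}$ for all $k$, with a constant depending also on $\alpha$. As $D\varphi$ is uniformly continuous, $\varphi f_k$ has twist $\lesssim r_k/\eps_k$ at scale $r_k$ for large $k$. Proposition \ref{prop:hofer} gives $\|\varphi f_k\|_\rH\to0$. Hence $\|\varphi\|_\rH\lesssim r_0+r_0^{3-1/\alpha}$.

Now let $\alpha\leqslant1/3$. Theorem \ref{thm:main} shows that (b) fails. Repeat the construction of Section \ref{sec:main} with $c=k$ and $\eta=2^{-k}$ at step $k$. The limit $\varphi^1$ is bi-$\frac13$-H\"older, and
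$$ 2\|\varphi^1\|_\cH\geqslant(c_{m_k}-c_{m_1})(\varphi^1)\longrightarrow\infty, $$
so (c) fails. Finally, apply Lemma \ref{lem:mean} with $H=0$, $c=1$ and $\Lambda=L_1$. Then $d_{1/3}(\phi_G^1,\id)\leqslant\eta$, while $2\|\phi_G^1\|_\rH\geqslant\lim_m(c_m-c_1)(G)\geqslant1-\eta$. So (d) fails. \qed

\subsection{Proof of Lemma \ref{lem:flow}}

We may assume $\eta<1/10$, and it suffices to obtain $\kappa\geqslant(1-4\eta)|U|$. Write $[\,\cdot\,]$ for the $\frac13$-H\"older seminorm.

\medskip\noindent{\em One disc.} Fix a smooth non-increasing function $h:[0,1]\to[0,1)$ that vanishes near $1$ and has $\int h>1-\eta$. The constants $C$ below depend only on $h$. Given $\sigma,\delta\in(0,1)$, choose a smooth staircase $q:[0,1]\to[0,1]$ with $|q-\id|\leqslant\delta$ and $0\leqslant q'\leqslant2/\sigma$, which is locally constant on an open set of measure at least $1-\sigma$. Put $\tilde h(u)=-\int_u^1h'(q(v))\,dv$. For small $\delta$ this function has the properties listed for $h$.

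Let $Z^s$ be the flow of $a\tilde h(|z|^2/\rho^2)$ on the disc of radius $\rho$. It rotates the circle $|z|^2=\rho^2u$ by the angle $\pm2as\rho^{-2}h'(q(u))$. So it is locally an isometry, for all $s$, on an open set that fills a fraction at least $1-\sigma$ of the disc.

Let $|s|\leqslant T$ and $D=Z^s-\id$. For two points of the disc at distance $\ell$, the increment of $D$ is at most $4\rho$. It is also at most
$$ 2\ell+CaT\rho^{-2}\ell+CaT\rho^{-1}\min\big(\delta,\ \ell/(\sigma\rho)\big). $$
Applying $\min(A,B)\leqslant A^{2/3}B^{1/3}$ to the three terms gives
$$ [D]\leqslant C\rho^{2/3}+C(aT)^{1/3}+CaT\rho^{-4/3}\sigma^{-1/3}\delta^{2/3}. $$
We can therefore fix $a\in(0,\eta)$ so that $[D]\leqslant\eta/8$ whenever $\rho$ is small and $\delta$ is small in terms of $\rho$ and $\sigma$.

\medskip\noindent{\em Generations.} We construct autonomous Hamiltonians $H_n$ with flows $Z_n^s$, and put
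$$ Y_n^s=Z_1^s\cdots Z_n^s,\qquad S_n=H_1+\dots+H_n . $$
We also construct open sets $O_n$ on which every $Y_n^s$ is locally an isometry. Start with $O_0=U$ and $S_0=0$.

Let $V_{n-1}=O_{n-1}\cap\{S_{n-1}<1-2a\}$. For small $\rho_n$, choose disjoint closed discs of radius $\rho_n$ in $V_{n-1}$ covering at least half of its area. On each of them let $H_n$ be the function above, with $\sigma=2^{-n}\eta$. Obtain $O_n$ by removing from $O_{n-1}$ the closed parts of these discs where $Z_n^s$ was not arranged to be locally isometric. Then
$$ S_n\leqslant1-a,\qquad\int H_n\geqslant\tfrac a4|V_{n-1}|,\qquad|U\setminus O_n|\leqslant\eta|U| . $$
The first two inequalities force $|V_p|\leqslant\eta|U|$ for some $p$. We stop there and put $Y^s=Y_p^s$. Note that $\int S_p\geqslant(1-2a)(1-2\eta)|U|\geqslant(1-4\eta)|U|$.

The Hamiltonian $K^{(n)}_s$ of $Y_n^s$ is non-negative and has the same integral as $S_n$. Moreover,
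$$ K^{(n)}_s\circ Y_n^s=\big(K^{(n-1)}_s\circ Y_{n-1}^s\big)\circ Z_n^s+H_n . $$
Choose $\rho_n$ so small that $S_{n-1}$ oscillates by at most $2^{-n}a$ on each new disc. By induction $|K^{(n)}_s\circ Y_n^s-S_n|\leqslant a$, so $K_s^{(n)}\leqslant1$.

It remains to check (2). The difference $g=Y_n^s-Y_{n-1}^s$ vanishes outside the new discs. On each of them it is $D$ followed by a linear isometry. Hence $|g|\leqslant2\rho_n$ and $[g]\leqslant\eta/4$. The same bounds hold for
$$ (Y_n^s)^{-1}-(Y_{n-1}^s)^{-1}=(Z_n^{-s}-\id)\circ(Y_{n-1}^s)^{-1}. $$
For a Lipschitz map $f$ and any $\ell>0$, treating distances below and above $\ell$ separately gives
$$ [f+g]\leqslant\max\big([g]+\mathrm{Lip}(f)\,\ell^{2/3},\ [f]+2\ell^{-1/3}\sup|g|\big). $$
The maps $(Y_{n-1}^s)^{\pm1}$ are uniformly Lipschitz for $|s|\leqslant T$. So for small $\rho_n$,
$$ [(Y_n^s)^{\pm1}-\id]\leqslant\max\big([(Y_{n-1}^s)^{\pm1}-\id],\ \eta/4\big)+2^{-n}\eta/4 . $$
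These seminorms therefore stay below $\eta/2$. Requiring also $\sum2\rho_n\leqslant\eta/2$ gives (2). \qed

\begin{remark}\label{rem:gen}
We record the structure of the flow for Section \ref{sec:flats}. It is a product $Z_1^s\cdots Z_p^s$ of \emph{generations}. The Hamiltonian $H_n$ is $a$ times a sum of translates of one function, its \emph{profile}, on disjoint discs of radius $\rho_n$. The profile has values in $[0,1]$ and mean at least $1-\eta$ on its disc. Every $Y_{n-1}^s$ is an isometry on each of these discs. Finally, $\rho_n$ may be taken as small as we wish once the earlier generations are fixed.
\end{remark}

\subsection{Proof of Lemma \ref{lem:mean}}

Put $\widehat H_t=H_t\circ\phi_H^t$ and take $\eta'>0$ small. Choose finitely many disjoint closed discs $U_i\subset M\setminus\Lambda$, each round in a chart, with total area at least $1-\eta'$. Take them so small that every $\widehat H_t$ oscillates by at most $\eta'$ on each. Pick $x_i\in U_i$ and set
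$$ b_i(t)=\int_0^t\big(c-\widehat H_u(x_i)\big)\,du . $$
Apply Lemma \ref{lem:flow} in $U_i$, with $T=\|H\|+|c|+1$ and a parameter at most $\eta'$, to obtain $K_{i,s}$ and $Y_i^s$. Let $G_t=\sum_ib_i'(t)K_{i,b_i(t)}$. Its flow on $U_i$ is $Y_i^{b_i(t)}$.

We have $H'_t\circ\phi_H^t=\widehat H_t+G_t$. On $U_i$ this is within $\eta'$ of
$$ (1-K_{i,b_i(t)})\,\widehat H_t(x_i)+K_{i,b_i(t)}\,c , $$
and elsewhere it equals $\widehat H_t$. For small $\eta'$ this gives the first two inequalities. The third holds when the parameters in Lemma \ref{lem:flow} are small enough, because composition on either side with the smooth maps $(\phi_H^t)^{\pm1}$ is continuous at the identity in the H\"older norm, uniformly in $t$. \qed

\subsection{Three planar lemmas}

The first lemma is Moser's theorem with a bound on the twist. The proof uses triangular rearrangements, as in Knothe's construction.

\begin{lemma}\label{lem:moser}
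Let $Q$ be an open square or round disc. Let $\mu_0,\mu_1$ be positive smooth densities on $Q$ whose difference has compact support and integral zero. Then $\mu_0=g^*\mu_1$ for a compactly supported diffeomorphism $g$ with $\tw(g,Q)\lesssim1$.
\end{lemma}

\begin{proof}
The map $(x,y)\mapsto(x,y\sqrt{1-x^2})$ takes the square $(-1,1)^2$ to the unit disc and preserves the vertical direction. So it suffices to treat the square.

Take a compactly supported cutoff $\beta$ equal to $1$ on the support of $\mu_0-\mu_1$, and a constant $\delta>0$ less than both densities on the support of $\beta$. Write $\mu_i=b+\nu_i$, where $\nu_i=\beta(\mu_i-\delta)\geqslant0$ and $b>0$ does not depend on $i$. The $\nu_i$ have the same mass $m$. Put
$$ \nu(x,y)=\frac1m\int\nu_1(x,y')\,dy'\int\nu_0(x',y)\,dx' . $$
The density $b+\nu$ has the same integral as $\mu_0$ on every horizontal line, and the same integral as $\mu_1$ on every vertical line. Monotone rearrangement along horizontal lines, followed by monotone rearrangement along vertical lines, gives a compactly supported $g$. Each of the two maps preserves a constant direction, so it has bounded twist by \eqref{eq:rot}.
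\end{proof}

\begin{lemma}\label{lem:fill}
Let $P\subset\R^2$ be a closed disc bounded by a smooth curve, or by at most six smooth arcs meeting transversally. Let $g$ be an embedding of a neighbourhood of $P$. Suppose that the sides of $P$ and their images have turning at most $K$, where $K\geqslant1$. Then $g$ can be changed on a compact subset of the interior of $P$ to an embedding $g'$ with $\tw(g',P)\lesssim K$. If $g$ preserves area, we can arrange that $g'$ does too.
\end{lemma}

\begin{proof}
By \eqref{eq:rot}, the twist of $g$ on $\partial P$ is $\lesssim K$, and so the same is true on a thin collar. Round the corners and shrink $P$ slightly within this collar. We may thus assume that $\partial P$ is smooth, and that it and its image have turning $\lesssim K$.

Let $F_0:\overline\D\to P$ and $F_1:\overline\D\to g(P)$ be Riemann maps; they are diffeomorphisms up to the boundary. The function $\arg F_i'$ is harmonic. At $e^{is}$ it equals the tangent angle of the boundary curve minus $s+\pi/2$. By the maximum principle, both maps have twist $\lesssim K$. It therefore suffices to find a diffeomorphism $k'$ of $\overline\D$, of bounded twist, that agrees with $k=F_1^{-1}gF_0$ near the boundary.

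Write $k(e^{is})=e^{ib(s)}$ with $|b(s)-s|\leqslant4\pi$. Let
$$ k_1(\rho e^{is})=\rho\, e^{i(s+\chi(\rho)(b(s)-s))}, $$
where $\chi$ rises from $0$ near the centre to $1$ near the boundary. This diffeomorphism preserves concentric circles and changes their tangent angles by at most $4\pi$, so its twist is bounded.

In collar coordinates $(s,t)$, $t\geqslant0$, the map $k_1^{-1}k$ has the form $(s+tu,\,te^{w})$ with $u,w$ smooth. Choose a cutoff $\beta(t)$ equal to $1$ near $0$, vanishing for $t\geqslant\delta$, and with $|t\beta'|\leqslant\delta$. Put $k_2=(s+\beta tu,\,te^{\beta w})$, extended by the identity. Then
$$ \partial_sk_2=(1,0)+O(\delta),\qquad\partial_tk_2=(\beta u,\,e^{\beta w})+O(\delta). $$
For small $\delta$, $k_2$ is a local diffeomorphism of the disc fixing the boundary, and hence a diffeomorphism. It nearly preserves the direction $\partial_s$, so its twist is bounded. Take $k'=k_1k_2$ and $g'=F_1k'F_0^{-1}$.

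If $g$ preserves area, the densities $F_0^*\omega$ and $(F_1k')^*\omega$ agree near $\partial\D$ and have the same integral. In that case precompose $k'$ with the map given by Lemma \ref{lem:moser}.
\end{proof}

The third lemma combines three known ideas. These are the expression of the action through winding numbers \cite{F,GG}, the comparison of winding with infinitesimal rotation \cite{Fl}, and conjugation by dilations, which is used with the action function in \cite{Hu}. We give the full argument.

\begin{lemma}\label{lem:alex}
Let $\psi$ be a compactly supported area-preserving diffeomorphism of a round disc $D$ of radius $R$, with $\tw(\psi,D)\leqslant K$ and $K\geqslant1$. Then $\psi=\phi_G^1$ for some $G$ compactly supported in $D$ with $\|G\|\lesssim KR^2$.
\end{lemma}

\begin{proof}
Centre $D$ at $0\in\mathbb C$. For $x\neq y$, let $W(x,y)$ be the continuous branch of $\arg\frac{\psi(x)-\psi(y)}{x-y}$ that vanishes when both points are near $\partial D$. We claim that $|W|\leqslant K+\pi$.

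Put $\gamma(t)=\psi(x+t(y-x))$. Let $w(t)$, $0<t\leqslant1$, be the branch of $\log\frac{\gamma(t)-\gamma(0)}{y-x}$ with $\Imm w(t)=W(x,x+t(y-x))$. The simple curve $w$ arrives horizontally from the far left; normalize $\arg w'$ to tend to $0$ as $t\to0$. Then
$$ \vartheta=\Imm w+\arg w' $$
is a branch of $\arg(\gamma'/(y-x))$, and $|\vartheta|\leqslant K+\pi$ by \eqref{eq:rot}. As $t\to0$, $\Imm w(t)$ tends to $\vartheta(0)$. Suppose instead that the supremum of $\Imm w$ is attained at some $t_*>0$. Follow $w$ up to $t_*$ and continue along a vertical ray upwards. The resulting curve is simple, so its total rotation is $\pi/2$ by the theorem of turning tangents. Hence $\arg w'(t_*)\in[0,\pi]$, and $\Imm w(t_*)\leqslant\vartheta(t_*)$. The infimum is treated in the same way, and the claim follows.

Let $\lambda=\frac12(p_1dp_2-p_2dp_1)$ and
$$ A(x)=\frac1{2\pi}\int_DW(x,y)\,dy . $$
Then $|A|\lesssim KR^2$. For $p\in D$ we have $\frac1{2\pi}\int_Dd_p\arg(p-y)\,dy=\lambda_p$. Since $\psi$ preserves area, it follows that $dA=\psi^*\lambda-\lambda$, and also that $A=0$ near $\partial D$.

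For $0<t\leqslant1$ put $\psi_t(x)=t\psi(x/t)$ and $A_t(x)=t^2A(x/t)$, so that $dA_t=\psi_t^*\lambda-\lambda$. If $X_t$ is the vector field of this path, its Hamiltonian is, up to sign, $\dot A_t\circ\psi_t^{-1}-\lambda(X_t)$. As $\lambda$ annihilates the radial field,
$$ \lambda(X_t)\circ\psi_t=-\tfrac1t\,dA_t(x)\cdot x,\qquad\text{while}\qquad\dot A_t=\tfrac1t\big(2A_t-dA_t(x)\cdot x\big). $$
So the Hamiltonian is $\pm\frac2tA_t\circ\psi_t^{-1}$, which is bounded by $2\max|A|$. Finally, if $H$ is any compactly supported Hamiltonian generating $\psi$, then $t_0^2H(\cdot/t_0)$ generates $\psi_{t_0}$. Take $t_0$ so small that this function is bounded by $R^2$, and concatenate the two paths.
\end{proof}

\subsection{Proof of Proposition \ref{prop:approx}}

Approximating $\varphi$ and replacing $r$ by $3r$, we may assume that $\varphi\in\Ham(M)$. Let $R=Lr$, where $L$ is a large fixed constant, and use the triangulation $\mathcal T_R$. Put $K=R/\eps$.

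\medskip\noindent{\em Step 1: curves with small turning.} Let $\sigma$ be one of the circles $\partial B_v(2R)$, or the part of an edge outside the discs $B_v(R)$. We claim that, within distance $O(r)$ of $\sigma$, there is a smooth simple curve $\sigma'$ such that $\varphi^{-1}(\sigma')$ has turning $\lesssim K$. For a circle, $\sigma'$ is closed and surrounds $v$. For an edge, it is an arc whose ends are within $O(r)$ of those of $\sigma$. The constant in $O(r)$ does not depend on $L$.

In a chart containing $\varphi^{-1}(\sigma)$, take a square lattice whose squares have diameter comparable to $\eps$ and at most $\eps$. Let $Z$ be the union of the closed squares that meet $\varphi^{-1}(\sigma)$. Then $\varphi(Z)$ lies within distance $r$ of $\sigma$. Since $\varphi$ preserves area, $Z$ has area $\lesssim R^2$, so it contains $m\lesssim K^2$ lattice edges. Push $\varphi^{-1}(\sigma)$ into the lattice within $Z$. From the resulting walk extract a simple path with the same ends or, in the closed case, a simple cycle whose image surrounds $v$. Round its corners to get a smooth simple curve $\gamma$, and put $\sigma'=\varphi(\gamma)$.

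On a simple arc, the direction of the chord extends continuously to the diagonal, where it is the tangent direction. So the change of the tangent angle between $\gamma(s)$ and $\gamma(t)$ is the sum of the changes of $\arg(\gamma(u)-\gamma(s))$ and of $\arg(\gamma(t)-\gamma(u))$ as $u$ runs from $s$ to $t$. Seen from any point, an edge or rounded corner at distance about $j\eps$ contributes $O(1/(1+j))$ to such a change. There are only $O(1+j)$ of them at that distance. Therefore $m$ edges contribute $O(\sqrt m)=O(K)$ in total, which proves the claim.

\medskip\noindent{\em Step 2: a diffeomorphism with small twist.} Denote the curves just found by $c_v$ for vertices and $c_e$ for edges. For large $L$ the arcs $c_e$ are disjoint, and $c_e$ meets $c_v$ only if $v$ is an end of $e$. After a $C^1$-small perturbation, these intersections are transverse. If $e$ joins $v$ to $w$, keep only the part of $c_e$ from its last point on $c_v$ to its first subsequent point on $c_w$. These arcs and the curves $c_v$ form a trivalent graph $\Gamma'$. Let $\Gamma$ be the graph formed by the circles $\partial B_v(2R)$ and the parts of the edges outside them. Its faces are discs and hexagons.

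The arcs leaving $c_v$ cross the annulus between $c_v$ and $\partial B_v(4R)$ disjointly, and they first reach the outer circle next to the corresponding edges. So their cyclic order on $c_v$ is that of the edges at $v$. Thus $\Gamma$ and $\Gamma'$ are isomorphic as ribbon graphs. The complements of their regular neighbourhoods then have the same Euler characteristic and the same number of boundary circles, so all faces of $\Gamma'$ are discs. Hence there is a diffeomorphism $h$ of $M$ taking $\Gamma$ to $\Gamma'$ and realizing this isomorphism.

The boundary of each face of $\Gamma'$ lies within distance $O(R)$ of the corresponding face of $\Gamma$. The face is the small side of that curve, because the other side contains distant vertices. So $h$ has displacement $\lesssim R$.

The map $\varphi^{-1}h$ takes the sides of the faces of $\Gamma$ to curves of turning $\lesssim K$. Apply Lemma \ref{lem:fill} on every face. We obtain a diffeomorphism $f_1$ of twist $\lesssim K$ at scale $R$. The images of the faces are unchanged, so $g=\varphi f_1$ has displacement $\lesssim R$.

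\medskip\noindent{\em Step 3: area and flux.} Let $\mu=f_1^*\omega=g^*\omega$. Take a partition of unity $\{\beta_i\}$ subordinate to a cover by balls of radius $R$ with bounded overlap. The forms $\beta_i\omega$ and $g^*(\beta_i\omega)$ have the same integral, and both are supported in a chart square $Q_i$ of side $O(R)$. Divide the squares into a bounded number of classes, each consisting of disjoint squares.

Starting from $\mu$, add $\frac12\big(\beta_i\omega-g^*(\beta_i\omega)\big)$ for all $i$ in one class at a time, and run through the classes twice. We end at $\omega$. The intermediate forms are at least $\mu/2$ during the first pass and at least $\omega/2$ during the second, so they are positive. By Lemma \ref{lem:moser}, each stage is realized by a diffeomorphism of displacement $\lesssim R$ and bounded twist at scale $R$. Precomposing $f_1$ with these maps gives an area-preserving diffeomorphism $f_2$ that satisfies the same estimates as $f_1$.

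The signed areas between the loops $\gamma_i$ and their images under $\varphi f_2$ are $O(R)$. Cancel them by precomposing $f_2$ with the time-$1$ map of a symplectic vector field of $C^1$ norm $O(R)$. For the resulting map $f$, the diffeomorphism $\varphi f$ is Hamiltonian. Hence so is $f$, and the estimates persist. \qed

\subsection{Proof of Proposition \ref{prop:hofer}}

We fragment $\theta$ along vertices, edges and faces. This scheme is that of \cite{EPP,Se}; what we add is control of the twist. Fix a large integer $n$, then a constant $L$ much larger than $n^3$, and put $R=Lr$. Constants in the twist bounds may depend on $n$ and $L$. Constants in bounds of the form $O(R/n)$, $O(R^2/n)$ or $O(1/n)$ do not.

\medskip\noindent{\em Step 1: vertices.} For each vertex $v$ of $\mathcal T_R$ we construct an area-preserving diffeomorphism $\chi_v$ supported in $B_v(3R)$. It will equal $\theta$ on $B_v(2R)$, and have displacement $O(R/n)$ and twist $\lesssim K$.

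Rescale the chart so that $B_v(2R)$ is the unit disc $\D$. Then $\theta$ has displacement $\delta=O(1/L)$. Let $S$ be the circle of radius $1+1/n$. Choose $n$ nearly equally spaced rays from the origin that are transverse to $\theta(\partial\D)$. On the $i$-th ray, let $\sigma_i'$ be the segment from $S$ inwards to its first point $a_i$ on $\theta(\partial\D)$.

Join $\theta^{-1}(a_i)$ to the outer end of $\sigma_i'$ by an arc $\sigma_i$ that is transverse to the concentric circles and stays within $O(\delta)$ of the ray. Choose it to begin along $\theta^{-1}(\sigma_i')$ and to end along $\sigma_i'$. The arcs $\sigma_i$ cut the annulus between $\partial\D$ and $S$ into quadrilaterals $P_i$. The arcs $\sigma_i'$ cut the annulus between $\theta(\partial\D)$ and $S$ into quadrilaterals $P_i'$.

The areas of $P_i$ and $P_i'$ differ by $O(\delta)$, and the two total areas agree. Bending the middle thirds of the $\sigma_i$ sideways by $O(n^2\delta)$, which is much less than $1/n$, we make the areas of $P_i$ and $P_i'$ equal for all $i$. The arcs $\sigma_i$ are still transverse to the circles, so they have bounded turning.

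There is now an area-preserving diffeomorphism that equals $\theta$ near $\overline\D$, is the identity near and outside $S$, and takes $P_i$ to $P_i'$. All sides of these quadrilaterals have turning $\lesssim K$. Applying Lemma \ref{lem:fill} on each $P_i$ gives $\chi_v$. The displacement bound holds because $P_i\cup P_i'$ has diameter $O(1/n)$.

The Hamiltonian diffeomorphism $\theta_1=(\prod_v\chi_v)^{-1}\theta$ is the identity on all the discs $B_v(2R)$. It has displacement $O(R/n)$ and twist $\lesssim K$ at scale $R$.

\medskip\noindent{\em Step 2: flux.} For an oriented edge $e$, let $a(e)$ be the signed area between $e$ and $\theta_1(e)$. The arc $\theta_1(e)$ is simple, agrees with $e$ near its ends, and lies within $O(R/n)$ of $e$. Hence $a(e)=O(R^2/n)$. The cochain $a$ is closed because $\theta_1$ preserves area, and exact because $\theta_1$ is Hamiltonian. So $a(e)=F(w)-F(v)$ for an edge from $v$ to $w$. Any two vertices are joined by $O(1/R)$ edges, so we may take $|F|\lesssim R$.

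Choose a partition of unity $\{\beta_v\}$ with $\beta_v=1$ on $B_v(2R)$, with $\beta_v$ supported within $O(R)$ of $v$, and with $j$-th derivatives $O(R^{-j})$ for $j=1,2$. Let $G_0=\pm\sum_vF(v)\beta_v$. Then $\|G_0\|\lesssim R$, its gradient is $O(R/n)$, and its second derivatives are $O(1/n)$. Its flow fixes the discs $B_v(2R)$, has displacement $O(R/n)$, and has bounded twist at scale $R$.

For the right choice of sign, $\theta_2=(\phi^1_{G_0})^{-1}\theta_1$ has zero signed area between $e$ and $\theta_2(e)$ for every edge $e$. It retains the properties listed for $\theta_1$.

\medskip\noindent{\em Step 3: edges and faces.} Around the part of each edge $e$ outside the discs $B_v(R)$, take a thin rectangle $N_e$ of width comparable to $R$. Choose these rectangles to be disjoint, to meet no other edge, to have sides of bounded turning, and to have their short sides inside the discs $B_v(3R/2)$. For large $n$, the arc $\theta_2(e\cap N_e)$ lies in $N_e$ and agrees with $e$ near its ends. It divides $N_e$ into parts of the same areas as $e$ does.

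So there is an area-preserving diffeomorphism $\chi_e$, compactly supported in $N_e$, that equals $\theta_2$ near $e\cap N_e$. By Lemma \ref{lem:fill}, applied to the two halves of $N_e$, we may assume that its twist is $\lesssim K$. The map $(\prod_e\chi_e)^{-1}\theta_2$ is the identity near the $1$-skeleton. It is therefore a product of maps $\chi_T$, supported in the open triangles $T$ and of twist $\lesssim K$. We have obtained
$$ \theta=\Big(\prod_v\chi_v\Big)\,\phi^1_{G_0}\,\Big(\prod_e\chi_e\Big)\Big(\prod_T\chi_T\Big). $$

Each of the maps $\chi$ is supported in a chart disc of radius $O(R)$. By Lemma \ref{lem:alex}, it is generated in that disc by a Hamiltonian of size $\lesssim KR^2$. Within each of the three products the factors commute, and they fall into a bounded number of classes in which these discs are disjoint. Run the flows in each class simultaneously. Concatenating the resulting bounded number of flows and the flow of $G_0$ gives $G$. \qed

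\subsection{Proof of Theorem \ref{thm:flats}}\label{sec:flats}

We use Sikorav's trick \cite{Si} in the form of \cite[Lemma 2.1 and Remark 2.2]{Bu}. It says the following. Suppose we are given Hamiltonian diffeomorphisms supported in disjoint discs of area $A$ in a connected surface. Their product differs from the product of their copies, transported to the first disc, by the time-$1$ map of a normalized Hamiltonian of uniform norm less than $3A$. Applying this four times, with one auxiliary disc, gives:

\begin{itemize}
\item[$(*)$] Let $h$ be a function supported in a disc of area $A$. Consider two Hamiltonians of the form $\sum_j\lambda_j(t)h_j$, where in each the $h_j$ are copies of $h$ on disjoint discs of small diameter. If they have the same value of $\sum_j\int_0^1\lambda_j\,dt$, then their time-$1$ maps differ by the time-$1$ map of a normalized Hamiltonian of uniform norm less than $12A$.
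\end{itemize}

\medskip\noindent{\em Construction.} We choose inductively disjoint closed chart discs $U_k$, flows $Y_k^s$ in them, and indices $m_1<m_2<\cdots$. The diameters of the $U_k$ tend to $0$, their total area is less than $1/2$, and $U_k$ avoids $L_{m_j}$ for $j<k$.

The flow $Y_k^s$ is given by Lemma \ref{lem:flow} with $T=T_k=4k/\omega(U_k)$. Its parameter $\eta_k\leqslant2^{-k}$ is so small that $d_{1/3}(Y_k^s,\id)\leqslant2^{-k}$ for $|s|\leqslant T_k$. Let $\kappa_k\geqslant\omega(U_k)/2$ be the integral of its Hamiltonian. We require the radii of its generations to satisfy $12\pi\sum\rho_n^2\leqslant2^{-k}$, and one further smallness condition stated below.

For $S=(S_1,S_2,\dots)\in l^\infty$, with $S_0=0$, put
$$ \Phi(S)=\prod_kY_k^{s_k},\qquad s_k=(S_k-S_{k-1})/\kappa_k . $$
Since $|s_k|\leqslant T_k$ for large $k$, this is a bi-$\frac13$-H\"older element of $\OHam(M)$. The first $k$ factors are generated by a Hamiltonian with integral $S_k$. As $S_1,\dots,S_k$ range over $[-k,k]$, these Hamiltonians form a compact family. By the Calabi and Hofer-Lipschitz properties, we can choose $m_k$ so that $c_{m_k}$ is within $1/k$ of $S_k$ on the whole family. With $\tau_k=c_{m_k}-c_{m_{k+1}}$, we get as in Section \ref{sec:main}
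\begin{equation}\label{eq:tau}
\tau_k(\Phi(S))=S_k-S_{k+1}+o(1).
\end{equation}

\medskip\noindent{\em Additivity.} Let $Z^s$ be a generation of $Y_k^s$, of radius $\rho$, and let $X^s$ be the product of the preceding generations. By Remark \ref{rem:gen}, $X^{s'}Z^s(X^{s'})^{-1}$ is the same twist as $Z^s$ on another family of round discs. So by $(*)$, applied inside $U_k$, interchanging $Z^s$ and $X^{s'}$ costs less than $12\pi\rho^2$. By induction over the generations, $(Y_k^{s+s'})^{-1}Y_k^sY_k^{s'}$ is generated in $U_k$ by a Hamiltonian of uniform norm at most $2^{-k}$.

These Hamiltonians have disjoint supports of shrinking diameter, and their sum converges uniformly. Hence $\Phi(S+S')^{-1}\Phi(S)\Phi(S')\in\Hameo(M)$. Thus $S\mapsto[\Phi(S)]\in\OHam(M)/\Hameo(M)$ is a homomorphism.

\medskip\noindent{\em Upper bound.} Suppose that $|S_k|\leqslant b\leqslant1$ for all $k$, and that $S_k=0$ for $k<\ell$, where $\ell$ is large. List all generations of all the flows consecutively. Let $P_n$ be the product of the first $n$ of them, each taken at its time $s_k$, and let $\gamma_n$ be the integral of the corresponding Hamiltonian. Each $\gamma_n$ lies between two consecutive terms of $S$, so $|\gamma_n|\leqslant b$.

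We construct Hamiltonians $F_n$ with $F_0=0$ and $\int_MF_{n,t}\,\omega=\gamma_n$ for all $t$. Suppose that the $n$-th generation belongs to $Y_k^s$ and has radius $\rho_n$. Choose disjoint discs $D_j\subset M$ of area $\pi\rho_n^2$ and small diameter, for instance rounded squares, with total area at least $1-\eta_k$. Let $h_j$ be a copy of the profile on $D_j$, and let $x_j\in D_j$. Put $\widehat F_t=F_{n-1,t}\circ\phi^t_{F_{n-1}}$ and
$$ F_n=F_{n-1}\sharp G,\qquad G_t=\sum_j\big(\gamma_n+e(t)-\widehat F_t(x_j)\big)h_j , $$
where $e(t)$ is determined by the condition $\int_MF_{n,t}\,\omega=\gamma_n$.

As the times $s_i$ range over $[-T_i,T_i]$, the functions $\widehat F$ form a $C^1$-bounded family that depends only on earlier choices. Our last condition on $\rho_n$ is that all of them oscillate by at most $o_n$ on each $D_j$, where the $o_n$ belonging to $Y_k^s$ have sum at most $\eta_k$.

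The function $\sum h_j$ has values in $[0,1]$ and integral at least $1-2\eta_k$. So $|e|\leqslant C\eta_k$ as long as $\|F_{n-1}\|\leqslant2$, with $C$ an absolute constant. As in the proof of Lemma \ref{lem:mean},
$$ \|F_n\|\leqslant\max\big(\|F_{n-1}\|,\ b+C\eta_k\big)+o_n . $$
Also $F_n=0$ as long as $k<\ell$. By induction, $\|F_n\|\leqslant b+O(2^{-\ell})\leqslant2$.

The integral of $G$ is $\gamma_n-\gamma_{n-1}$. By $(*)$, $\phi_G^1$ is within Hofer distance $12\pi\rho_n^2$ of the $n$-th factor of $P_n$. Hence $d_\rH(\phi^1_{F_n},P_n)=O(2^{-\ell})$. By \eqref{eq:unnormalized}, $\|P_n\|_\cH\leqslant b+O(2^{-\ell})$. The same bound holds for $\Phi(S)$, since $\|\cdot\|_\cH$ is lower semicontinuous under uniform limits.

Changing finitely many terms of $S$ changes $\Phi(S)$ by an element of $\Ham(M)$. Letting $\ell\to\infty$, we conclude that $\Phi(S)\in\FHomeo(M)$ and
\begin{equation}\label{eq:upper}
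\|[\Phi(S)]\|_\cH\leqslant\limsup|S_k|
\end{equation}
whenever the right side is less than $1$. The general case follows by dividing $S$ by a large integer and using additivity.

\medskip\noindent{\em Lower bound.} Let $\psi\in\Hameo(M)$. The Hofer-Lipschitz, Calabi and $C^0$-continuity properties give $\tau_k(\psi)\to0$. They also give $|\tau_k(\Phi(S))-\tau_k(\psi)|\leqslant2\|\psi^{-1}\Phi(S)\|_\cH$. By \eqref{eq:tau},
\begin{equation}\label{eq:lower}
\|[\Phi(S)]\|_\cH\geqslant\tfrac12\limsup|S_k-S_{k+1}| .
\end{equation}

For $u\in l^\infty$ take $S(u)=(u_1,-u_1,u_2,-u_2,\dots)$. Then \eqref{eq:upper} and \eqref{eq:lower} give $\|[\Phi(S(u))]\|_\cH=\limsup|u_k|$. Composing $u\mapsto[\Phi(S(u))]$ with any linear section $l^\infty/c_0\to l^\infty$ gives the required embedding. \qed

\subsection{Additional remarks}

\subsubsection{The two Hofer norms}

Following Le Roux \cite{L}, it is asked in \cite{Bu} whether $\|\cdot\|_\cH$ and $\|\cdot\|_\rH$ agree on $\Ham(M)$. With the normalization used there and here, they do not. Let $H:M\to[0,1]$ equal $1$ near $L_1$ and have mean $\eps<1/2$. Lagrangian control for $c_1$ gives $\|\phi_H^1\|_\rH\geqslant1-\eps$, while \eqref{eq:unnormalized} applied to $H-\frac12$ gives $\|\phi_H^1\|_\cH\leqslant\frac12$. This is only an effect of the normalization. It says nothing about Le Roux's question for the norm defined by $\max H-\min H$.

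\subsubsection{What remains open}

Corollary \ref{cor:main} settles the H\"older scale, including its endpoint. We do not know whether the integral condition in Theorem \ref{thm:regular} is sharp among moduli that differ from $\delta^{1/3}$ by logarithmic factors. The questions of \cite{Bu} on torsion in $\FHomeo(M)/\Hameo(M)$, and on the non-degeneracy of its pseudo-norm, are not answered here.

\begin{thebibliography}{CHMSS2}

\bibitem[Bu]{Bu} L. Buhovsky, {\em On two remarkable groups of area-preserving homeomorphisms}, arXiv:2204.08020.

\bibitem[CHMSS1]{CHMSS-1} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini, I. Smith, {\em Quantitative Heegaard Floer cohomology and the Calabi invariant}, arXiv:2105.11026.

\bibitem[CHMSS2]{CHMSS-2} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini, I. Smith, {\em Subleading asymptotics of link spectral invariants and homeomorphism groups of surfaces}, arXiv:2206.10749.

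\bibitem[CHS1]{CHS-1} D. Cristofaro-Gardiner, V. Humili\`ere, S. Seyfaddini, {\em Proof of the simplicity conjecture}, arXiv:2001.01792.

\bibitem[CHS2]{CHS-2} D. Cristofaro-Gardiner, V. Humili\`ere, S. Seyfaddini, {\em PFH spectral invariants on the two-sphere and the large scale geometry of Hofer's metric}, arXiv:2102.04404.

\bibitem[Ed]{Ed} O. Edtmair, {\em Packing stability and the subleading asymptotics of symplectic Weyl laws}, arXiv:2509.15390.

\bibitem[ES]{ES} O. Edtmair, S. Seyfaddini, {\em A universal extension of helicity to topological flows}, arXiv:2508.10609.

\bibitem[EPP]{EPP} M. Entov, L. Polterovich, P. Py, {\em On continuity of quasi-morphisms for symplectic maps}, arXiv:0904.1397.

\bibitem[F]{F} A. Fathi, {\em Transformations et hom\'eomorphismes pr\'eservant la mesure. Syst\`emes dynamiques minimaux}, Th\`ese, Orsay, 1980.

\bibitem[Fl]{Fl} A. Florio, {\em Torsion and linking number for a surface diffeomorphism}, Math. Z. 292 (2019).

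\bibitem[GG]{GG} J.-M. Gambaudo, \'E. Ghys, {\em Enlacements asymptotiques}, Topology 36 (1997).

\bibitem[Ha]{Ha} P. Ha\"issinsky, {\em L'invariant de Calabi pour les hom\'eomorphismes quasiconformes du disque}, C. R. Acad. Sci. Paris, Ser. I 334 (2002), 635--638.

\bibitem[Hu]{Hu} V. Humili\`ere, {\em The Calabi invariant for some groups of homeomorphisms}, arXiv:0811.3133.

\bibitem[L]{L} F. Le Roux, {\em Six questions, a proposition and two pictures on Hofer distance for Hamiltonian diffeomorphisms on surfaces}, CRM Proc. Lecture Notes 52 (2010).

\bibitem[MT]{MT} C. Y. Mak, I. Trifa, {\em Hameomorphism groups of positive genus surfaces}, preprint, 2023.

\bibitem[OM]{OM} Y.-G. Oh, S. M\"uller, {\em The group of Hamiltonian homeomorphisms and $C^0$-symplectic topology}, J. Symplectic Geom. 5 (2007), 167--219.

\bibitem[PS]{PS} L. Polterovich, E. Shelukhin, {\em Lagrangian configurations and Hamiltonian maps}, Compos. Math. 159 (2023).

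\bibitem[Se]{Se} B. Serraille, {\em The sharp $C^0$-fragmentation property for Hamiltonian diffeomorphisms and homeomorphisms on surfaces}, arXiv:2403.15767.

\bibitem[Si]{Si} J.-C. Sikorav, {\em Syst\`emes hamiltoniens et topologie symplectique}, ETS Editrice, Pisa, 1990.

\end{thebibliography}

\end{document}
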